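\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\ps}{\prec_*}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HC}{\mathrm{HC}}

\title{Growth models rescaling to KPZ at every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weakly nonlinear $1+1$-dimensional growth models, without assuming
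symmetry or Gaussianity. If the nonlinearity has size $\delta$ and the effective
coupling vanishes below order $\delta^k$, we show that the model converges to the
Hopf--Cole solution of the KPZ equation on the scale $\delta^{-2k}$. In particular,
generic ``balanced'' polynomial models of high degree rescale to KPZ with a
non-zero coupling, contrary to an expectation of Hairer and Quastel.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $W$ be Gaussian space-time white noise. The Hopf--Cole solution of the KPZ equation
\begin{equation}\label{e:KPZ}
\pd_t h=\pd_x^2h+\lambda(\pd_xh)^2+W
\end{equation}
is $h^{(\lambda)}_\HC=\lambda^{-1}\log Z$, where $Z$ solves
$\pd_tZ=\pd_x^2Z+\lambda ZW$ in the It\^o sense. The process $Z$ is continuous
\cite{Wal} and strictly positive \cite{Mue}. For $\lambda=0$ we read \eqref{e:KPZ}
as the additive stochastic heat equation.

Hairer and Quastel \cite{HQ} derived \eqref{e:KPZ} from the models
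\begin{equation}\label{e:HQ}
\pd_th=\pd_x^2h+\sqrt\eps\,F(\pd_xh)+\eta\;,
\end{equation}
with $F$ an even polynomial and $\eta$ a smooth, reflection symmetric Gaussian field.
They showed that on the length scale $\eps^{-1}$ the limit is $h_\HC^{(\lambda)}$ with
$\lambda=\frac12\E F''(\Psi)$, where $\Psi$ is the stationary slope of the linear
equation. They called the model \emph{balanced} if this number vanishes, and asked
whether KPZ, or any other non-Gaussian process, then appears on a larger scale. They
expected that it does not \cite[Sec.~1.3, item~5]{HQ}.

The theorem of \cite{HQ} has been extended to non-polynomial even $F$ by Hairer and Xu
\cite{HX} and by Kong and Zhao \cite{KZ}, and to Poisson noise and polynomial smoothing
mechanisms by Kong, Wang and Xu \cite{KWX}. General mixing noises were treated by
Hairer and Shen \cite{HS} for the quadratic equation. For related models with an explicit
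invariant measure, see Gubinelli and Perkowski \cite{GP} and Yang \cite{Y1,Y2}.
In all of these works the driving nonlinearity has size $L^{-1/2}$, where $L$ is the scale of
observation, so the coupling is given by first order perturbation theory. Duch \cite{Duc}
allows larger coefficients in a class of polynomial equations, but he chooses the relevant
coefficients by renormalisation conditions imposed at the scale of observation. This does
not determine what a given model such as \eqref{e:HQ} does beyond the scale $\eps^{-1}$.

In this article we determine it on all polynomial scales up to the one at which KPZ
appears. We consider the more general model
\begin{equation}\label{e:model}
\pd_th=\pd_x^2h+F(\delta,\pd_xh)+\eta\;,\qquad \eta=\rho*\xi\;,
\end{equation}
where $\delta>0$ is small.

\begin{assumption}\label{a:main}
The function $F$ is smooth on $[-1,1]\times\R$, each of its derivatives has at most
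polynomial growth, and $F(0,\cdot)=0$. The function $\rho\colon\R^2\to\R$ is smooth,
compactly supported, and has integral $1$. The noise $\xi$ is a L\'evy white noise with all
moments: the $j$th cumulant of $\xi(\varphi)$ is $\mathfrak c_j\int\varphi^j$, with
$\mathfrak c_1=0$ and $\mathfrak c_2=1$.
\end{assumption}

Gaussian white noise and the compensated Poisson process are examples. No parity is imposed
on $F$ or on $\rho$.

\subsection{Weakly asymmetric scaling at every order}

Start \eqref{e:model} on the line from $h(0,x)=px$ and expand formally,
$h=\sum_{j\ge0}\delta^jh_j^p$. Each $h_j^p$ is a finite sum of iterated integrals against
the heat kernel $P$ and its spatial derivative $P'$. We set
\begin{equation}\label{e:lambda}
\Lambda_{T,j}=\frac1{2T}\,\pd_p^2\,\E h_j^p(T,0)\Big|_{p=0}\;,\qquad
\lambda_j=\lim_{T\to\infty}\Lambda_{T,j}\;,
\end{equation}
whenever the limit exists. Here $T$ runs over the powers of $4$. Thus $2\lambda_j$ is the
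$j$th coefficient of the curvature of the growth speed as a function of the tilt.

\begin{theorem}\label{t:main}
Let Assumption~\ref{a:main} hold and let $k\ge1$. Suppose that
$\lambda_1,\dots,\lambda_{k-1}$ exist and vanish. Then $\lambda_k$ exists, and there are
constants $b_\delta,c_\delta$ with the following property. Let $h$ solve \eqref{e:model} on
the circle of length $L=\delta^{-2k}$, with Lipschitz initial data such that
$L^{-1/2}h(0,L\,\cdot)$ converges uniformly to some $h_{\mathrm{in}}\in C(S^1)$. Then, for every $t_*>0$,
\[
(t,x)\mapsto L^{-1/2}\bigl(h(L^2t,\,Lx-b_\delta L^2t)-c_\delta L^2t\bigr)
\]
converges in law in $C([0,t_*]\times S^1)$ to $h_\HC^{(\lambda_k)}$ started from $h_{\mathrm{in}}$.

If $F(\delta,\cdot)$ and $\rho(t,\cdot)$ are even, then $b_\delta=0$. If moreover $\xi$ is the
rescaling of one fixed Gaussian white noise $W$, the convergence holds in probability.
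\end{theorem}

\begin{remark}
Write $\Psi=P'*\eta$. If $F(\delta,u)=\delta^kF_k(u)+O(\delta^{k+1})$, then
\eqref{e:lambda} gives $\lambda_j=0$ for $j<k$ and $\lambda_k=\frac12\E F_k''(\Psi)$. Both
regimes of \cite{HQ} are of this special kind. The weakly asymmetric regime is $k=1$,
$\delta=\sqrt\eps$. In the intermediate disorder regime
$\pd_th=\pd_x^2h+f(\pd_xh)+\delta\eta$, with $f(u)\sim au^{2m}$ at $0$, the function $h/\delta$
solves \eqref{e:model} with $F=\delta^{-1}f(\delta u)$, and $k=2m-1$. Already in these cases
Theorem~\ref{t:main} removes the symmetry and Gaussianity assumptions of \cite{HQ}. It allows
all continuous initial data, and accordingly uses the uniform topology instead of a H\"older one.
\end{remark}

\subsection{The balanced case}

Our second result concerns the original setting of \cite{HQ}.

\begin{theorem}\label{t:balanced}
Consider \eqref{e:HQ} with $F$ an even polynomial, $\xi$ Gaussian and $\rho(t,\cdot)$ even.
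\begin{enumerate}
\item If $F$ is balanced, then $\lambda_1=\lambda_2=0$. Hence, on the circle of length
$\eps^{-3}$ and in the sense of Theorem~\ref{t:main},
\[
\eps^{3/2}h(\eps^{-6}t,\eps^{-3}x)-C_\eps t\;\longrightarrow\;h_\HC^{(\lambda_3)}
\]
for suitable constants $C_\eps$.
\item For every $\rho$ and all large enough $m$, $\lambda_3$ is a non-zero cubic form on the space
of balanced even polynomials of degree at most $2m$.
\item For every $m\ge2$ there is a non-constant even polynomial of degree at most $2m$ with
$\lambda_1=\dots=\lambda_{2m-2}=0$.
\end{enumerate}
\end{theorem}

By the first two statements, every balanced polynomial of degree at most $2m$ outside a cubic
hypersurface rescales to the nonlinear KPZ equation, once $m$ is large. This answers the question of
\cite{HQ}. The third statement shows that the Gaussian regime can persist up to an arbitrarily large power
of $\eps^{-1}$.

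\subsection{Possible generalisations}

If all the $\lambda_j$ vanish, Theorem~\ref{t:main} gives a Gaussian limit on each scale
$\delta^{-2k}$ and says nothing about superpolynomial scales. We do not know whether this can
happen for a non-constant $F$ in the setting of Theorem~\ref{t:balanced}. Our proof uses many
derivatives of $F$, so it does not recover the low regularity results of \cite{KZ,KWX} for
$k=1$. It also uses the maximum principle, which excludes higher order smoothing mechanisms.
We do not treat the whole line.

\subsection{Standing assumptions and terminology}\label{s:conv}

We fix $k$ and work on a circle of length $L\in[\delta^{-2k},\delta^{-K}]$, with $K$ fixed but
arbitrary. A \emph{scale} is a power of two $\ell=\ell(\delta)$ with
$1\le\ell\lesssim\delta^{1/5-2k}$, and $T=\ell^2$ is the corresponding time. We put
\[
\theta=\delta^{1/20}\;.
\]
We take $\rho$ to be supported in $(0,1)\times\R$, which is only a choice of the origin and the
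unit of time. We write $(\F_t)$ for any filtration to which $\xi$ is adapted and such that
the noise after time $t$ is independent of $\F_t$.

Adapting a notation from \cite{EKY}, we write $X\prec B$, or $X=\mathcal O(B)$, if
$\|X\|_{L^q}\le C_{q,\kappa}\delta^{-\kappa}B$ for all $q<\infty$ and $\kappa>0$. We call $X$
\emph{negligible} if $X\prec\delta^n$ for all $n$. An event has \emph{overwhelming} probability
if the probability of its complement is negligible. We use three elementary facts without comment.
A bound valid for all families indexed by $\delta$ is uniform in any further index, since one can
select the worst index for each $\delta$. The relation $\prec$ is preserved by maxima over
$\delta^{-C}$ indices. It is therefore preserved by suprema over regions of polynomial size,
for fields whose H\"older norms have polynomially bounded moments.

\section{Methodology}

When $k>1$, the nonlinearity can be larger than the one allowed in \cite{HQ} by a factor
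$\delta^{1-k}$, and its effect is small only because of cancellations. We do not exhibit these
cancellations diagram by diagram. Instead we describe the evolution over a time $\ell^2$, and
pass from a scale $r$ to the scale $Nr$ by composing $N^2$ such evolutions. Here $N$ is a small
power of $\delta^{-1}$. This is a renormalisation group argument in the spirit of
\cite{BKL,KM}. Any polynomial scale is reached in a bounded number of steps, so marginal terms
need no attention. Only three parameters have to be adjusted: a vertical speed $c$, a
horizontal speed $b$, and an exponent $\beta$.

The main quantity that we follow is the failure of $e^{\beta h}$ to solve the heat equation in
conditional mean. It obeys a linear recursion, and for this reason it stays of size $\delta$ in
natural units even when $\beta\ell^{1/2}$ is much larger. Exact and approximate Hopf--Cole transforms
were used in \cite{BG,DT,Y2}, and a transform with an adjusted exponent appears in two dimensions in
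\cite{LDD}. Our expansion of local quantities in the mesoscopic slope is a version, for expectations
only, of the second order Boltzmann--Gibbs principle of \cite{GJ}.

To identify $\beta$, we replace $\delta$ by $s\delta$ and keep all estimates smooth in
$s\in[-1,1]$. Control up to the scale $\ell$ then gives a Taylor expansion of $\beta$ with an
error smaller than $\ell^{-1/2}$. If the coefficients of this expansion vanish, the iteration can
be continued to a larger scale, which in turn gives a longer expansion. This bootstrap is
carried out in Section~\ref{s:constants}.

\section{The dynamics at a given scale}

\subsection{Moving frames and a priori bounds}

Let $s\in[-1,1]$ and let $\pi=(c,b,\beta)$ be a deterministic smooth function of $s$, which is
$\mathcal O(\delta)$ together with all its derivatives. We study
\begin{equation}\label{e:frame}
\pd_th=\pd_x^2h+G(\pd_xh)+\rho_b*\xi\;,\qquad
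G(u)=F(s\delta,u)-bu-c\;,
\end{equation}
where $\rho_b(t,x)=\rho(t,x-bt)$. The law of $\xi$ is invariant under shears. So if $h$ solves
\eqref{e:model} with parameter $s\delta$, then $h(t,x-bt)-ct$ solves \eqref{e:frame} for another
copy of $\xi$. In \eqref{e:frame} we use the same $\xi$ for all $s$.

Initial data are Lipschitz functions on $\R$ with $L$-periodic derivative. This includes the
identity function $\id$. Write $\Phi_t(h)$ for the solution of \eqref{e:frame} started from $h$,
and $\Phi^0_t(h)=P_th+X_t$ for the solution with $G=0$. Derivatives in $h$ are denoted by $D$.

\begin{lemma}\label{l:apriori}
Solutions are global and obey the comparison principle, also in strips. The $W^{1,\infty}$ norm of
$\pd_s^iD^j(\Phi_t(h)-h)[\varphi_1,\dots,\varphi_j]$ is bounded by a polynomial in $t$, in the
Lipschitz constants of $h,\varphi_1,\dots,\varphi_j$, and in the supremum norms of finitely many
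derivatives of $\rho_b*\xi$. Moreover $D\Phi_t(h)[\varphi](x)=\int\varphi(y)\,\mathcal G_t(x,dy)$ for a
probability kernel $\mathcal G_t$.
\end{lemma}

\begin{proof}
The maximum principle for the slope gives
$\|\pd_x\Phi_t\|_\infty\le\|\pd_xh\|_\infty+\int_0^t\|\pd_x\rho_b*\xi\|_\infty$. Hence
$B=1+\sup|G'(\pd_x\Phi)|$ is polynomially bounded. Each variation solves
$\pd_tv=\pd_x^2v+G'(\pd_x\Phi)\pd_xv+f$, where $f$ involves only the forcing and the slopes of variations
of lower order. Representing $v$ by the associated backward diffusion gives the kernel
$\mathcal G_t$ and bounds $v_t-v_0$. The parabolic gradient estimate on time intervals of length
$B^{-2}$ then bounds $\pd_xv$. The difference of two solutions solves an equation of the same
type with $f=0$.
\end{proof}

By this lemma, events of negligible probability can be discarded in all the estimates below.

\subsection{Admissible data and fitted parameters}

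With $\omega(d)=\min(d,d^{1/2})$, we set
\[
[f]_\ell=\sup_{0<|x-y|\le\ell}\frac{|f(x)-f(y)|}{\omega(|x-y|)}\;,\qquad
\|f\|_\ell=\ell^{-1/2}\|f\|_\infty+[f]_\ell\;.
\]
The heat semigroup contracts both. For $1\le r\le\ell$ one has $[f]_r\le[f]_\ell$,
$\|f\|_\ell\le3\|f\|_r$, $[f]_r\le r^{1/2}\|\pd_xf\|_\infty$, and
\begin{equation}\label{e:heat}
\|P_{r^2}f\|_r\lesssim r^{-1/2}\|f\|_\infty\;,\qquad
\|\pd_x^jP_tf\|_\infty\lesssim t^{\frac14-\frac j2}[f]_\ell\quad(j\ge1,\ 1\le t\le2\ell^2)\;.
\end{equation}

An initial condition $h$ is \emph{$\ell$-admissible} if it is $\F_0$-measurable and
$[h]_\ell\prec1$. For a functional $Y$ at scale $\ell$, we write $Y\ps B$, or
$Y=\mathcal O_*(B)$, if
\[
\pd_s^iD^jY(h)[\varphi_1,\dots,\varphi_j]\prec B
\]
for all $i,j\ge0$ and all $\ell$-admissible $h,\varphi_1,\dots,\varphi_j$, uniformly in $s$. In an
expression like $\|Y\|_\ell\ps B$, the derivatives are taken inside the norm. For example, the
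moment formula for integrals against $\xi$ gives $\|X_t\|_\ell\ps1$ for $t\le2\ell^2$.

We will often use the following interpolation principle:
\begin{equation}\label{e:interp}
Y\prec B\quad\text{and}\quad Y\ps\delta^{-C}B\qquad\Longrightarrow\qquad Y\ps B\;.
\end{equation}
It follows from the Landau--Kolmogorov inequality for the $L^q$-valued function
$(s,\sigma)\mapsto Y(h+\sum\sigma_i\varphi_i)$ on a cube, because $C$ does not depend on the
order of the derivative.

Fix a smooth function $\ee$ with bounded derivatives such that $\ee(y)=e^y-1$ for $|y|\le1$. Put
$\ee_\beta(y)=\ee(\beta y)/\beta$ and $\ee_0(y)=y$. Then
\begin{equation}\label{e:ebeta}
|\ee_\beta(y)-y|\lesssim|\beta|y^2\;,\qquad
|\pd_\beta\ee_\beta(y)-\tfrac12y^2|\lesssim|\beta||y|^3\;.
\end{equation}
The \emph{Hopf--Cole defect} at scale $\ell$ is
\begin{equation}\label{e:A}
A^{(\ell)}(h)(x)=\E\Bigl[\ee_\beta\bigl(\Phi_{T+1}(h)(x)-h(x)\bigr)
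-P_T\bigl[\ee_\beta\bigl(\Phi_1(h)-h(x)\bigr)\bigr](x)\Bigm|\F_0\Bigr]\;.
\end{equation}
It is a function of $\pd_xh$ and of the noise in the time interval $[-1,0]$. Both times are
shifted by one unit because the forcing after time $1$ is independent of $\F_0$. As a result,
$A^{(\ell)}$ vanishes if $G=0$ and $\beta=0$. Finally, we measure parameters by
\[
|\pi|_\ell=\ell^{3/2}|c|+\ell|b|+\ell^{1/2}|\beta|\;.
\]

\begin{definition}\label{d:fit}
We say that $\bar\pi=(\bar c,\bar b,\bar\beta)$ \emph{fits} the scale $\ell$ if
$|\bar\pi|_1\ps\delta$, $\ell^{1/2}\bar\beta\ps\theta^2$, and the following bounds hold for every
$\pi$ with $|\pi-\bar\pi|_\ell\ps\delta$, for $\ell$-admissible data, $t\le T+1$ and $q<\infty$:
\begin{align}
\|\Phi_t-\Phi_t^0\|_\ell&\ps\theta\;,\tag{H1}\label{H1}\\
\sup_x\Bigl(\int|y-x|^q\,\mathcal G_t(x,dy)\Bigr)^{1/q}&\prec\ell\;,\tag{H2}\label{H2}\\
\|A^{(\ell)}\|_\infty&\ps\delta\ell^{1/2}\;.\tag{H3}\label{H3}
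\end{align}
\end{definition}

\begin{lemma}\label{l:base}
The parameter $\bar\pi=0$ fits the scale $1$.
\end{lemma}

\begin{proof}
For $t\le2$, all the bounds of Lemma~\ref{l:apriori} are $\prec1$. Since $F(0,\cdot)=0$, it
follows that $G(\pd_x\Phi_t)\ps\delta$ and $G'(\pd_x\Phi_t)\prec\delta$. This gives \eqref{H1} by
Duhamel's formula, and it gives \eqref{H2}. By \eqref{e:ebeta},
\[
A^{(1)}=\E[\Phi_2-P_1\Phi_1|\F_0]+\mathcal O(\delta)
=\int_1^2P_{2-t}\E[G(\pd_x\Phi_t)|\F_0]\,dt+\mathcal O(\delta)\;.
\]
Thus $A^{(1)}\prec\delta$, and \eqref{H3} follows from \eqref{e:interp}.
\end{proof}

\subsection{Locality}

\begin{lemma}\label{l:local}
Assume \eqref{H1} and \eqref{H2} at scale $\ell$, and let $\kappa>0$. Consider two copies
$\Phi,\tilde\Phi$ of \eqref{e:frame} with $\ell$-admissible data $h,\tilde h$. Suppose that both the
data and the noises agree on the strip $|y-x|\le\delta^{-\kappa}\ell$. Then
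$\Phi_t(h)(x)-\tilde\Phi_t(\tilde h)(x)$ is negligible for $t\le T+1$.
\end{lemma}

\begin{proof}
We may assume $\kappa<1/10$. Let $d=\delta^{-\kappa}\ell/3$ and define
$\psi(y)=\ell^{-1/2}\min\bigl((|y-x|-d)_+,d\bigr)$, using the distance on the circle. This function
is admissible. By \eqref{H1}, every solution with admissible data stays within
$\mathcal O(\ell^{1/2})$ of its initial condition up to time $T+1$. On the other hand,
$\psi=\delta^{-\kappa}\ell^{1/2}/3$ at $|y-x|=2d$. So with overwhelming probability
\[
\Phi_t(h-\psi)\le\tilde\Phi_t(\tilde h)\le\Phi_t(h+\psi)
\]
on the parabolic boundary of the strip $|y-x|\le2d$, and therefore inside it. The same bounds hold
for $\Phi_t(h)$. It remains to note that
\[
\Phi_t(h+\psi)(x)-\Phi_t(h-\psi)(x)=\int_{-1}^1D\Phi_t(h+\sigma\psi)[\psi](x)\,d\sigma
\prec\|\psi\|_\infty(\ell/d)^q
\]
for every $q$, by \eqref{H2}.
\end{proof}

We draw two consequences. First, $A^{(\ell)}(h)(x)$ changes negligibly if $h$ is modified, within the
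admissible class, at distance greater than $\delta^{-\kappa}\ell$ from $x$. Second, resampling the
future noise outside the strip shows that the conditional covariance of $\Phi_T(h)(x)$ and $\Phi_T(h)(y)$
given $\F_0$ is negligible for $|x-y|\ge\delta^{-\kappa}\ell$, for every $\kappa>0$. We say that a
field with this property has \emph{range $\ell$}.

\begin{lemma}\label{l:mart}
Let $1\le r\le\ell\le L$ and $m\lesssim\ell^2/r^2$. Let $M_0,M_1,\dots$ be martingale differences with
values in functions on the circle. Assume that $\|M_n\|_\infty\prec r^{1/2}$ and that $M_n$ has range $r$
conditionally on the past. Then
\[
\Bigl\|\sum_{i=1}^{m-1}P_{ir^2}M_{m-1-i}\Bigr\|_\ell\prec1\;.
\]
\end{lemma}

\begin{proof}
The conditional variance of the $i$th term at a point is $\prec ri^{-1/2}$. For its increment over
a distance $d$ there is a further factor $\min(1,d^2/(ir^2))$. The sums over $i$ are
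$\prec\ell$ and $\prec\omega(d)^2$ respectively. Each single term has $\|\cdot\|_\ell\prec1$ by
\eqref{e:heat}. By the Burkholder--Rosenthal inequality \cite{Bur}, the $L^q$ norm of a martingale is
bounded by a constant times the sum of the $L^q$ norms of its conditional square function and of its
largest increment. The claim follows.
\end{proof}

\section{Renormalisation}\label{s:renorm}

This section is devoted to the proof of the following result.

\begin{proposition}\label{p:step}
Let $r$ and $\ell=Nr$ be scales with $1\le N\le\delta^{-1/1000}$. Suppose that $\bar\pi$ fits $r$ and that
$\ell^{1/2}\bar\beta\ps\theta^2$. Then there is $\hat\pi$ which fits $\ell$ and satisfies
$|\hat\pi-\bar\pi|_r\ps\delta$. If $F(\delta,\cdot)$ and $\rho(t,\cdot)$ are even and $\bar b=0$, then
$\hat b=0$.
\end{proposition}

We may assume $N\ge2$. Note that $N^{50}\theta\le1$. Until Section~\ref{s:choice}, $\pi$ is any
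parameter with $|\pi-\bar\pi|_r\ps\delta$. Then \eqref{H1}--\eqref{H3} hold at scale $r$, and
$\ell^{1/2}\beta\ps\theta^2$.

Let $h$ be $\ell$-admissible, and put $t_n=nr^2$ and $h_n=\Phi_{t_n}(h)$ for $n\le N^2$. We write $R_n$
and $A_n$ for the functionals $\Phi_{r^2}-\Phi^0_{r^2}$ and $A^{(r)}$ with the noise shifted by $t_n$.
Then
\begin{equation}\label{e:duhamel}
h_n-\Phi^0_{t_n}(h)=\sum_{i<n}P_{t_n-t_{i+1}}R_i(h_i)\;.
\end{equation}

\subsection{A first bound}

We claim that
\begin{equation}\label{e:crude}
\|\Phi_t-\Phi^0_t\|_r\ps N^2\theta\;,\qquad t\le T+1\;.
\end{equation}
Fix $s$, a finite set of admissible directions, and an order $j$. Let $\tau$ be the first $n$ at which
the left side of \eqref{e:duhamel}, or one of its derivatives of order at most $j$, has norm
$\|\cdot\|_r$ greater than $1$. We have $[\Phi_t^0]_r\le[\Phi^0_t]_\ell\ps1$. Hence $h_n$ and its
derivatives up to order $j$, multiplied by $\mathbf 1_{n<\tau}$, are $r$-admissible at time $t_n$.
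By \eqref{H1} at scale $r$ and the chain rule, $R_n(h_n)$ and its derivatives up to order $j$ have norm
$\prec\theta$ on $\{n<\tau\}$.

So \eqref{e:duhamel} gives the bound $N^2\theta$ for $n\le\tau\wedge N^2$.
Since $N^2\theta$ is bounded by a positive power of $\delta$, this forces $\tau>N^2$ with overwhelming probability. One
further incomplete step covers the remaining times. In particular, $h_n$ is $r$-admissible at time $t_n$.

\subsection{The fluctuations}

We now prove \eqref{H1} at scale $\ell$. Since slopes are $\prec1$, the nonlinearity contributes
$\mathcal O(\delta)$ during one unit of time. Using this and \eqref{e:ebeta} in \eqref{e:A}, we find
\begin{equation}\label{e:mean}
P_1\E[R_i(h_i)|\F_{t_i}]=A_i(h_i)+\mathcal O(\delta+|\beta|r)\prec\theta^2r^{1/2}\;.
\end{equation}
Split each $R_i(h_i)$ in \eqref{e:duhamel} into its conditional mean and a martingale difference.
For the last two values of $i$, both parts have $\|\cdot\|_\ell\prec\theta$ by \eqref{H1} at scale
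$r$. The other conditional means contribute $\mathcal O(N^2\theta^2)$, by \eqref{e:mean} and
\eqref{e:heat}. The other martingale differences contribute $\mathcal O(\theta)$, by
Lemmas~\ref{l:local} and~\ref{l:mart}. An incomplete last step adds $\mathcal O(\theta)$. Thus
$\|\Phi_t-\Phi^0_t\|_\ell\prec\theta$, and \eqref{H1} follows from \eqref{e:crude} and \eqref{e:interp}.

For \eqref{H2}, fix the noise. The kernel $\mathcal G_t$ is the composition of the kernels of the
individual steps, so it is the law of the endpoint of a Markov chain. The mean displacement in step
$i$ is $DR_i(h_i)[\id]$, which is $\prec\theta r$ in supremum norm. The $L^q$ norm of this displacement
is $\prec r$, uniformly in the starting point. Burkholder's inequality for the chain bounds the total
displacement by $N^2\theta r+Nr\lesssim\ell$. This proves \eqref{H2} at scale $\ell$.

\subsection{The defect}

Let $\psi_n=P_{t_n}h$. For $j=1,2$, let $\mathcal Q_j(h)$ be the average of
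$P_{T-t_{n+1}}[(\pd_x\psi_n)^j]$ over $1\le n<N^2$. By \eqref{e:heat},
\begin{equation}\label{e:Q}
\mathcal Q_j(h)\prec\ell^{-j/2}\;,\qquad\mathcal Q_j(p\,\id)=p^j\;.
\end{equation}

\begin{lemma}\label{l:structure}
There are deterministic $a_0,a_1,a_2$, depending on $\pi$ but not on $h$, such that
$a_j\ps\delta Tr^{(j-3)/2}$ and
\begin{equation}\label{e:structure}
A^{(\ell)}(h)=a_0+a_1\mathcal Q_1(h)+a_2\mathcal Q_2(h)+\mathcal O(\delta\ell^{1/2})\;.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and put $z_n=\ee_\beta(\Phi_{t_n+1}(h)-h(x))$. By telescoping,
\[
A^{(\ell)}(h)(x)=\sum_{n<N^2}P_{T-t_{n+1}}\E\bigl[z_{n+1}-P_{r^2}z_n\bigm|\F_0\bigr](x)\;.
\]
If $|\beta u|,|\beta v|\le\frac12$, then $\ee_\beta(u+v)=\ee_\beta(u)+\ee'(\beta u)\ee_\beta(v)$. We apply
this at the point $y$ with $u=h_n(y)-h(x)$. Points at distance greater than $\delta^{-\kappa}\ell$
from $x$ contribute negligibly. For the other points, \eqref{H1} gives
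$\beta u,\beta v\prec\delta^{-\kappa}\theta^2$. Up to a negligible error we therefore have
\[
\E\bigl[z_{n+1}-P_{r^2}z_n\bigm|\F_{t_n}\bigr](y)=\ee'(\beta u)A_n(h_n)(y)\;,
\]
with $\ee'(\beta u)=1+\mathcal O(\theta)$. By \eqref{H3} at scale $r$ and \eqref{e:crude}, replacing $h_n$
by $\Phi^0_{t_n}(h)$ costs $\mathcal O(N^2\theta\delta r^{1/2})$ in each term. Since $N^4\theta\le1$,
\begin{equation}\label{e:linear}
A^{(\ell)}(h)=\sum_{1\le n<N^2}P_{T-t_{n+1}}\E\bigl[A_n(\Phi^0_{t_n}(h))\bigm|\F_0\bigr]
+\mathcal O(\delta r^{1/2})\;.
\end{equation}
We will compute the $n$th term up to an error $\mathcal O(\delta r^{1/2}n^{-3/4})$. Such errors are
acceptable, because they add up to $\mathcal O(\delta r^{1/2}N^{1/2})=\mathcal O(\delta\ell^{1/2})$.

Let $Y_n=X_{t_n}-\E[X_{t_n}|\F_0]$. The field $\E[X_{t_n}|\F_0]$ involves only the noise in $[-1,0]$.
Its slope is therefore $\prec t_n^{-3/4}$, and its seminorm $[\,\cdot\,]_r$ is $\prec n^{-3/4}$. So we
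may replace $\Phi^0_{t_n}(h)$ by $Y_n+\psi_n$. By \eqref{e:heat},
\begin{equation}\label{e:psi}
\|\pd_x\psi_n\|_\infty\prec r^{-1/2}n^{-1/4}\;,\qquad
\|\pd_x^2\psi_n\|_\infty\prec r^{-3/2}n^{-3/4}\;.
\end{equation}
To evaluate $A_n$ at a point $y$, write $\psi_n$ as its tangent at $y$ plus a remainder. By
Lemma~\ref{l:local}, we can cut the remainder off smoothly at distance $\delta^{-\kappa}r$ from $y$. It
then has $[\,\cdot\,]_r\prec\min(1,\delta^{-\kappa}n^{-3/4})$. As $\kappa$ is arbitrary, \eqref{H3} allows us to
drop it. The pair $(A_n,Y_n)$ is independent of $\F_0$ and translation invariant in law. The $n$th conditional
expectation in \eqref{e:linear} has thus been replaced by $\alpha_n(\pd_x\psi_n)$, where
\[
\alpha_n(p)=\E A_n(Y_n+p\,\id)(0)\;.
\]
By \eqref{H3}, $\pd_p^j\alpha_n(p)\ps\delta r^{(1+j)/2}$ for $p\prec r^{-1/2}$.

It remains to remove the dependence on $n$. Let $\alpha=\alpha_{N^2}$. After a shift in time,
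$\alpha(p)=\E A_n(Y_n+Y'+p\,\id)(0)$, where $Y'$ is the linear response at time $t_n$ to the noise in
$[t_n-T,0]$. The field $Y'$ is centred and independent of $(A_n,Y_n)$, and $[Y']_r\prec n^{-1/4}$. In a
Taylor expansion in $Y'$ the linear term has mean zero. Hence
\[
\pd_p^j(\alpha_n-\alpha)(0)\prec\delta r^{(1+j)/2}n^{-1/2}\;.
\]
Combining this with \eqref{e:psi} and the bound on $\pd_p^3\alpha_n$, we obtain
\[
\alpha_n(\pd_x\psi_n)=\alpha_n(0)+\alpha'(0)\,\pd_x\psi_n+\tfrac12\alpha''(0)(\pd_x\psi_n)^2
+\mathcal O(\delta r^{1/2}n^{-3/4})\;.
\]
The claim follows with $a_0=\sum_n\alpha_n(0)$, $a_1=(N^2-1)\alpha'(0)$ and
$a_2=\frac12(N^2-1)\alpha''(0)$.
\end{proof}

\subsection{Choice of the new parameters}\label{s:choice}

Set $\mathfrak a(p;\pi)=\E A^{(\ell)}(p\,\id)(0)$ for $|p|\le\ell^{-1/2}$. Suppose that
\begin{equation}\label{e:goal}
\mathfrak a(p;\pi)\prec\delta\ell^{1/2}\qquad\text{for }p\in\{0,\pm\ell^{-1/2}\}\;.
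\end{equation}
Then \eqref{e:Q} and \eqref{e:structure} give $a_j\prec\delta\ell^{(1+j)/2}$, and so
$A^{(\ell)}(h)\prec\delta\ell^{1/2}$ for all admissible $h$. We also have $A^{(\ell)}\ps\ell^{1/2}$, by
\eqref{H1} and $\ell^{1/2}\beta\ps1$. So \eqref{e:goal} implies \eqref{H3}, by \eqref{e:interp}.

Let $H_t$ be the height at the origin in \eqref{e:model}, with parameter $s\delta$ and initial
condition $p\,\id$. Its law does not involve $\pi$. By translation invariance,
$\Phi_t(p\,\id)(y)$ has the law of $py+H_t-(c+bp)t$. Hence
\[
\mathfrak a(p;\pi)=\E\,\ee_\beta\bigl(H_{T+1}-(c+bp)(T+1)\bigr)
-\int P_T(y)\,\E\,\ee_\beta\bigl(py+H_1-c-bp\bigr)\,dy\;.
\]
By \eqref{H1}, the two arguments of $\ee_\beta$ are, in law, $X_{T+1}(0)+\mathcal O(\theta\ell^{1/2})$
and $py+X_1(0)+\mathcal O(\theta\ell^{1/2})$. Here $X$ may be taken with $b=0$, at a cost
$\mathcal O(\delta\ell^{1/2})$. With $w=\frac12\E X_{T+1}(0)^2-\frac12\E X_1(0)^2$, so that $|w|\lesssim\ell$, we get
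from \eqref{e:ebeta}
\begin{equation}\label{e:jac}
\pd_c\mathfrak a=-T(1+\mathcal O(\theta))\;,\qquad
\pd_b\mathfrak a=p\,\pd_c\mathfrak a\;,\qquad
\pd_\beta\mathfrak a=w-Tp^2+\mathcal O(\theta\ell)\;.
\end{equation}
These estimates hold for all $\pi$ with $|\pi-\bar\pi|_r\ps\delta$.

Now let $a_j$ be the constants of Lemma~\ref{l:structure} for $\pi=\bar\pi$, and define
\[
\hat\beta=\bar\beta+\frac{a_2}T\;,\qquad\hat b=\bar b+\frac{a_1}T\;,\qquad
\hat c=\bar c+\frac{a_0}T+\frac{wa_2}{T^2}\;.
\]
Then $|\hat\pi-\bar\pi|_r\ps\delta$. We have
$\mathfrak a(p;\bar\pi)=a_0+a_1p+a_2p^2+\mathcal O(\delta\ell^{1/2})$. Integrating \eqref{e:jac} from
$\bar\pi$ to $\hat\pi$ cancels this polynomial, with an error $\mathcal O(\theta N^2\delta r^{1/2})$.
Thus \eqref{e:goal} holds for $\hat\pi$. By \eqref{e:jac} again, it holds for every $\pi$ with
$|\pi-\hat\pi|_\ell\ps\delta$. Every such $\pi$ satisfies $|\pi-\bar\pi|_r\ps\delta$, so
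\eqref{H1} and \eqref{H2} hold for it as well, and $\hat\pi$ fits $\ell$. In the symmetric case,
reflection shows that $\alpha$ is even, so that $a_1=0$. This proves Proposition~\ref{p:step}.\qed

\section{Behaviour of the renormalisation constants}\label{s:constants}

\subsection{Expansion of the coupling}

Let $g$ be an admissible function, not depending on $s$, such that $(\pd_xg,\xi)$ is translation invariant in
law. For the solution $h$ of \eqref{e:model} on the circle, with parameter $\delta'$ and initial condition
$g+p\,\id$, set
\[
\Lambda_T^g(\delta')=\frac1{2T}\,\pd_p^2\int_0^T\E F(\delta',\pd_xh(t,0))\,dt\,\Big|_{p=0}\;,
\qquad\Lambda_T=\Lambda_T^0\;.
\]
These functions are smooth by Lemma~\ref{l:apriori}. The $j$th Taylor coefficient of $\Lambda_T$ at $0$
is the analogue on the circle of $\Lambda_{T,j}$. Since $\ell\lesssim\delta^{1/5}L$ and the heat kernel has
Gaussian tails, the two differ negligibly.

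\begin{lemma}\label{l:curv}
Let $\pi$ fit $\ell$, with $\beta\ps B$. If $g=0$, or if $b=0$, then
\[
\Lambda^g_T(s\delta)-\beta\ps\delta\ell^{-1/2}+\theta B\;.
\]
\end{lemma}

\begin{proof}
Let $|p|\le\ell^{-1/2}$ and expand $\E A^{(\ell)}(g+p\,\id)(0)$ using
$\ee_\beta(y)=y+\frac12\beta y^2+O(\beta^2|y|^3)$. By Duhamel's formula and translation invariance, the
linear terms give
\[
\int_1^{T+1}\E G(\pd_x\Phi_t)\,dt=\int_0^T\E G(\pd_x\Phi_t)\,dt+\mathcal O(\delta)\;.
\]
The second derivative of the last integral at $p=0$ is $2T\Lambda_T^g(s\delta)$, because
$\E\pd_x\Phi_t$ is affine in $p$. The cubic terms are $\mathcal O(\theta B\ell)$. In the quadratic terms we
replace $\Phi$ by $\Phi^0$, at the same cost. They then form a quadratic polynomial in $p$ with leading
term $-\beta Tp^2$. The whole expression is $\mathcal O(\delta\ell^{1/2})$ by \eqref{H3}. By
\eqref{e:interp}, we may differentiate the resulting estimate in $s$, and twice in $p$ at the price of a
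factor $\ell$. Dividing by $2T$ gives the claim.
\end{proof}

\begin{proposition}\label{p:expansion}
Suppose that $\lambda_1,\dots,\lambda_{k-1}$ exist and vanish. Then $\lambda_k$ exists, and every scale
$\ell\asymp\delta^{1/5-2k}$ is fitted by a parameter $\pi$ with
\[
\beta=\lambda_k(s\delta)^k+\mathcal O_*(\delta^{k+1/20})\;.
\]
If $F(\delta,\cdot)$ and $\rho(t,\cdot)$ are even, one can take $b=0$.
\end{proposition}

\begin{proof}
A \emph{chain} is a sequence of scales $1=\ell_0\le\dots\le\ell_m$ with $m$ independent of $\delta$ and
$\ell_{i+1}/\ell_i\le\delta^{-1/1000}$. Any two scales lie on a common chain. Lemma~\ref{l:base} and
Proposition~\ref{p:step} produce parameters $\pi_i$ fitting $\ell_i$, for as long as
$\ell_{i+1}^{1/2}\beta_i\ps\theta^2$. They satisfy $\pi_0=0$ and
\begin{equation}\label{e:cauchy}
\beta_j-\beta_i\ps\delta\ell_i^{-1/2}\;,\qquad i\le j\;.
\end{equation}
For $1\le\mu\le k$, let $\mathrm P(\mu)$ be the following statement. On every chain with
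$\ell_m\lesssim\delta^{1/5-2\mu}$, this construction reaches the end and
\begin{equation}\label{e:Pmu}
\beta_i\ps\delta^\mu+\delta\ell_i^{-1/2}\;.
\end{equation}
On such a chain, \eqref{e:Pmu} implies the condition needed for the next step. Hence
$\mathrm P(1)$ follows from \eqref{e:cauchy}.

Assume $\mathrm P(\mu)$, put $\nu=\mu+\frac1{20}$, and consider scales in the window
\begin{equation}\label{e:window}
\delta^{2-2\nu}\lesssim\ell\lesssim\delta^{1/5-2\mu}\;.
\end{equation}
There $\delta\ell^{-1/2}\lesssim\delta^\nu$. If $\ell=\ell_i$ and $\ell'=\sqrt{T'}$ are two scales of a chain
that lie in the window, then Lemma~\ref{l:curv} and \eqref{e:cauchy} give
\begin{equation}\label{e:stable}
\Lambda_T(s\delta)-\beta_i\ps\delta^\nu\;,\qquad
\Lambda_T(s\delta)-\Lambda_{T'}(s\delta)\ps\delta^\nu\;.
\end{equation}
Given a power of two $\ell$, use the second bound with $\ell'=2\ell$ and
$\delta=\delta_\ell:=\ell^{-1/(2\nu-2)}$. Differentiating $j$ times at $s=0$ yields
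\[
|\Lambda_{4T,j}-\Lambda_{T,j}|\le C_{j,\kappa}\,\delta_\ell^{\,\nu-j-\kappa}\;.
\]
The left side depends only on $T$, so we can sum over the powers of two. For $j<\nu$, we find that
$\lambda_j$ exists and that $\Lambda_{T,j}-\lambda_j\prec\delta_\ell^{\nu-j}$. For $j\ge\nu$, we find that
$\Lambda_{T,j}\prec\delta_\ell^{\nu-j}$.

Next we bound the Taylor remainder for $\ell\asymp\delta^{2-2\nu}$. If $\gamma>0$ is small, this scale also
lies in the window \eqref{e:window} belonging to $\delta_0=\delta^{1-\gamma}$. Therefore
$\Lambda_T(s\delta_0)\ps1$, and the remainder of order $n$ of $\Lambda_T$ on $[-\delta,\delta]$ is
$\mathcal O(\delta^{\gamma n})$. Taking $n$ large and using \eqref{e:interp}, we obtain
\begin{equation}\label{e:expansion}
\Lambda_T(s\delta)=\sum_{1\le j<\nu}\lambda_j(s\delta)^j+\mathcal O_*(\delta^\nu)\;.
\end{equation}
By \eqref{e:stable}, the same expansion holds for $\beta_i$ whenever $\ell_i$ lies in the window.

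If $\nu\le k$, the sum in \eqref{e:expansion} vanishes. Every chain, prolonged if necessary, has a scale
$\ell_i$ in the window, and there $\beta_i\ps\delta^\nu$. By \eqref{e:cauchy}, this gives
\eqref{e:Pmu} with exponent $\nu$ at all earlier scales and, successively, at all later ones. Thus
$\mathrm P(\nu)$ holds. After $20(k-1)$ repetitions we arrive at $\mathrm P(k)$. The expansion
\eqref{e:expansion} with $\mu=k$ then proves the proposition.
\end{proof}

\subsection{The third order coefficient}\label{s:third}

In this subsection we work in the setting of Theorem~\ref{t:balanced}, with nonlinearity $\delta F(u)$. The map
$h\mapsto-h$ changes the signs of $\delta$, $p$ and $\eta$. Hence
\begin{equation}\label{e:parity}
\Lambda_{T,j}=0\qquad\text{for even }j\;.
\end{equation}
In particular, $\lambda_3$ exists for every balanced $F$.

Let $Q(z)=\E\Psi(z)\Psi(0)$ on the line, and let $C_0=Q(0)$. The function $Q$ is the convolution of
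$\frac12P_{|t|}(x)$ with $\rho*\rho(-\,\cdot)$, and it is even in $x$. Let $\mathrm H_n$ be the monic Hermite
polynomials for the variance $C_0$.

\begin{proposition}\label{p:third}
For all large even $n$, the coefficient of $a$ in the polynomial
$a\mapsto\lambda_3(\mathrm H_n+a\mathrm H_{2n+2})$ is strictly negative.
\end{proposition}

\begin{proof}
Take $k=3$ and $L=\delta^{-K}$ with $K$ large. Let $g$ be a primitive of the stationary linear slope on the circle
at time $0$. By Proposition~\ref{p:expansion} and Lemma~\ref{l:curv},
$\Lambda^g_T(s\delta)=\lambda_3(s\delta)^3+\mathcal O_*(\delta^{3+1/20})$. So the third Taylor coefficient
of $\Lambda_T^g$ tends to $\lambda_3$. For $|t|\le T$ and $|x|\le L/2$, the covariance on the circle is $Q+O(1/L)$, so we
may replace it by $Q$. Writing out the third order of the perturbation series, we get
\[
\lambda_3=\lim_{T\to\infty}\frac1{2T}\int_0^TV_t''(0)\,dt\;,
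\]
where
\begin{equation}\label{e:V}
V_t(p)=\iint\Bigl(P'_{01}P'_{12}\,\E[F_0'F_1'F_2]+\tfrac12P'_{01}P'_{02}\,\E[F_0''F_1F_2]\Bigr)dz_1\,dz_2\;.
\end{equation}
Here $z_0=(t,0)$, the points $z_1,z_2$ range over positive times, $P'_{ij}=P'(z_i-z_j)$, and the subscript
$i$ on $F$ means evaluation at $p+\Psi(z_i)$.

Consider the part of $V_t''(0)$ that is linear in $a$. One vertex carries $\mathrm H_{2n+2}$ and the other two
carry $\mathrm H_n$. There are four derivatives in total. Suppose that $d$ of them fall on the large vertex.
Wick's formula then leaves $d-3$ contractions between the two small vertices, so $d\ge3$.

The large vertex cannot be a leaf, since a leaf receives at most two derivatives. If it lies between the two
kernels $P'$ and $d=3$, the spatial integral over $z_2$ vanishes, because $P'$ is odd and $Q$ is even. Two
terms remain, both with the large vertex at $z_0$. They are the first term of \eqref{e:V} with $d=3$ and
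the second with $d=4$. Counting contractions and letting $t\to\infty$, the coefficient of $a$ equals
\[
\tfrac12(2n+2)!\,C_0^{2n-1}\bigl(I_n+\tfrac12J_n\bigr)\;,
\]
where, with $q=Q/C_0$,
\begin{align*}
I_n&=n\iint P'(z)\,q(z)^{n-1}\,P'(z')\,q(z+z')^n\,dz\,dz'\;,\\
J_n&=n^2\iint P'(z)\,q(z)^{n-1}\,P'(z')\,q(z')^{n-1}\,q(z-z')\,dz\,dz'\;.
\end{align*}

To justify the limit $t\to\infty$ and to evaluate these integrals, we use two facts. First,
$P'(\cdot,x)$ has constant sign and $\int_0^\infty P'(t,x)\,dt=-\frac12\operatorname{sgn}x$. Second,
\[
|q(t,x)|\le(1+c_0x^2)^{-1/2}
\]
for some $c_0>0$. Indeed, $q$ has an absolutely continuous spectral measure. So $|q|<1$ away from the origin,
and the Hessian of $q$ at the origin is negative definite. Moreover $|q|\lesssim(|x|+|t|^{1/2})^{-1}$. These facts show
that both integrals converge absolutely.

Let $\gamma=-\frac12\pd_x^2q(0)>0$, and substitute $z=(\tau/n,y/\sqrt n)$ and likewise for $z'$. Each measure
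$P'(z)\,dz$ gains a factor $n^{-1/2}$. The function $q(z)^{n-1}$ tends to $e^{-\gamma y^2}$ and is bounded
by $C(1+y^2)^{-2}$. By dominated convergence,
\[
I_n\to\frac14\iint\operatorname{sgn}(y)\operatorname{sgn}(y')\,e^{-\gamma y^2-\gamma(y+y')^2}\,dy\,dy'
=-\frac\pi{8\gamma}\;.
\]
The last equality is seen in polar coordinates in the plane $(y,y+y')$, where the product of signs is positive on a
quarter of the angles.

In $J_n$, oddness allows us to replace $q(z-z')$ by its mixed difference in the
two spatial variables. This difference is bounded by $C|yy'|/n$, and $n$ times it tends to $2\gamma yy'$. Hence
\[
J_n\to2\gamma\Bigl(\frac12\int|y|e^{-\gamma y^2}dy\Bigr)^2=\frac1{2\gamma}\;.
\]
We conclude that $I_n+\frac12J_n\to(2-\pi)/(8\gamma)<0$.
\end{proof}

\section{Main convergence results}

\subsection{Convergence at every order}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $L=\delta^{-2k}$, a scale $\ell\asymp\delta^{1/5}L$, and the parameter $\pi$ of
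Proposition~\ref{p:expansion} at $s=1$. Then $L^{1/2}\beta\to\lambda_k$. We set $b_\delta=b$ and
$c_\delta=c$, and we work with \eqref{e:frame}. Both this equation and the Hopf--Cole flow contract the supremum
norm. We may therefore assume that $h(0,x)=L^{1/2}h_{\mathrm{in}}(x/L)$ with $h_{\mathrm{in}}$ smooth. From now on
$t_n=nT$ and $h_n=h(t_n,\cdot)$, for $n\le m:=\lceil t_*L^2/T\rceil\asymp\delta^{-2/5}$.

\medskip\noindent\emph{Coupling with Gaussian noise.}
If $\xi$ is Gaussian, let $W=\xi$. Otherwise, divide space-time into boxes of duration $\ell$ and width
between $\ell^{1/2}$ and $2\ell^{1/2}$. We use the following result of Bobkov \cite{Bob}. A sum of $n$
i.i.d.\ centred variables of unit variance is at $q$-Wasserstein distance at most $C$ from
$\mathcal N(0,n)$, where $C$ depends only on $q$ and on the moment of order $q+2$. Using the quantile coupling
independently in each box, we obtain a Gaussian white noise $W$ whose mass on each box differs from that of
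$\xi$ by $\mathcal O(1)$. Put
\[
\zeta_n(x)=\int_{t_n}^{t_{n+1}}\!\!\int P_{t_{n+1}-t}(x-y)\,W(dt,dy)\;.
\]
The kernels of $\zeta_0$ and of $X_T-\E[X_T|\F_0]$ both differ from the box averages of the heat kernel by
$O(\ell^{1/4})$ in $L^2$, and the second difference is bounded. Hence these two fields differ by
$\mathcal O(\ell^{1/4})$, which is $\mathcal O(\theta\ell^{1/2})$.

\medskip\noindent\emph{A discrete stochastic heat equation.}
Let $Z_n=e^{\beta h_n}$ and $V_n=(Z_n-1)/\beta$, with $V_n=h_n$ if $\beta=0$. Fix a large constant $B$, and let
$\mathsf M=\delta^{-o(1)}$ be chosen below. Let $\tau$ be the first $n$ at which $[h_n]_\ell>\mathsf M$ or
$\|h_n\|_\infty>BL^{1/2}$. On $\{n<\tau\}$, the function $h_n$ is admissible and $Z_n^{\pm1}\le C_B$. We claim that on this event
\[
\ee_\beta(h_{n+1}-h_n)=Z_n^{-1}(P_TV_n-V_n)+\zeta_n+M_n+E_n\;,
\]
where $M_n\prec\theta\ell^{1/2}$ is a martingale difference of range $\ell$, and
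$E_n\prec1+\delta\ell^{1/2}\lesssim\delta^{9/10}\ell^{1/2}$.

Indeed, the conditional mean is given by \eqref{H3}. Removing the two unit time shifts from \eqref{e:A}
costs $\mathcal O(1)$, and replacing $\ee$ by the exponential under $P_T$ costs a negligible amount. The bound on
$M_n$ follows from \eqref{H1}, \eqref{e:ebeta} and the coupling. Its range is given by
Lemma~\ref{l:local}.

With overwhelming probability $|\beta(h_{n+1}-h_n)|\le1$, and then
\begin{equation}\label{e:scheme}
V_{n+1}=P_TV_n+(1+\beta V_n)\zeta_n+Z_n(M_n+E_n)\;,\qquad n<\tau\;.
\end{equation}
When \eqref{e:scheme} is iterated, the terms $E_n$ contribute $\mathcal O(\delta^{1/2}\ell^{1/2})$ in total.
Apply Lemma~\ref{l:mart} with $(\ell,L)$ in place of $(r,\ell)$. It shows that the total contribution of the $M_n$ is
$\mathcal O(\theta L^{1/2})$, and that its oscillation over distances at most $\ell$ is
$\mathcal O(\theta\ell^{1/2})$.

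\medskip\noindent\emph{Comparison with the continuous equation.}
Let $\mathcal V$ solve $\pd_t\mathcal V=\pd_x^2\mathcal V+(1+\beta\mathcal V)W$ with initial condition $V_0$. By the usual moment
bounds \cite{Wal}, the increments of $\beta\mathcal V$ over parabolic distance $\ell$ are
$\prec(\ell/L)^{1/2}\lesssim\theta^2$. Hence $\mathcal V_n=\mathcal V(t_n,\cdot)$ satisfies
\[
\mathcal V_{n+1}=P_T\mathcal V_n+(1+\beta\mathcal V_n)\zeta_n+M_n'\;,
\]
where $M'_n\prec\theta\ell^{1/2}$ is again a martingale difference of range $\ell$.

For deterministic $f$ and $0\le j\le m$, the Gaussian variable $P_{jT}[f\zeta_n](x)$ has variance at most
$C\ell(1+j)^{-1/2}P_{jT}[f^2](x)$. Set
$d_n=\sup_x\|\mathbf 1_{n\le\tau}(V_n-\mathcal V_n)(x)\|_{L^q}$. Burkholder's inequality gives
\[
d_n^2\lesssim\beta^2\ell\sum_{i<n}(n-i)^{-1/2}d_i^2+\delta^{-\kappa}\theta^2L\;.
\]
Since $\beta^2\ell\lesssim m^{-1/2}$, Gronwall's lemma yields
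\begin{equation}\label{e:close}
\max_{n\le\tau\wedge m}\|V_n-\mathcal V_n\|_\infty\prec\theta L^{1/2}\;.
\end{equation}

\medskip\noindent\emph{Removal of the stopping time.}
Consider the oscillation of $V_n$ over distances at most $\ell$, for $n<\tau$. The initial condition and the error
terms in \eqref{e:scheme} contribute at most $C\ell^{1/2}$, with overwhelming probability. The remaining part is
$\sum_{i<n}P_{t_n-t_{i+1}}[\mathbf 1_{i<\tau}Z_i\zeta_i]$. Its last term is bounded by
$C_B\|\zeta_{n-1}\|_\infty$. The other terms are smooth, and their increments are conditionally Gaussian with variance
at most $C_B\ell(n-i)^{-3/2}$.

These bounds do not depend on $\mathsf M$. We can therefore choose
$\mathsf M=\delta^{-o(1)}\to\infty$ such that, with probability tending to one, all these oscillations are at most
$(\mathsf M\ell)^{1/2}$, and the linear response $X_T$ of every step satisfies $[X_T]_\ell\le\mathsf M^{1/2}$.
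For $n<\tau$ we then have $[P_Th_n]_\ell\le C_B\mathsf M^{1/2}$, and so $[h_{n+1}]_\ell\le\mathsf M$ by \eqref{H1}.
Thus, with probability tending to one, $\tau$ is not caused by the seminorm.

The rescaling of $\mathcal H=\beta^{-1}\log(1+\beta\mathcal V)$ is the Hopf--Cole solution with coupling
$L^{1/2}\beta$. By continuity in the coupling and strict positivity, it converges to
$h_\HC^{(\lambda_k)}$. On the event $\sup|\mathcal H|\le(B-1)L^{1/2}$, the bound \eqref{e:close} shows that, with
probability tending to one, $\tau>m$ and $\max_n\|h_n-\mathcal H(t_n)\|_\infty=o(L^{1/2})$. The probability of
this event is close to one if $B$ is large. Between the times $t_n$, the height moves by
$\mathcal O(\ell^{1/2})$, by \eqref{H1}. This proves convergence in law.

In the symmetric Gaussian case we have $b=0$ and $W=\xi$, so the convergence holds in probability.
\end{proof}

\subsection{The balanced case}

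\begin{proof}[Proof of Theorem~\ref{t:balanced}]
The first statement follows from \eqref{e:parity} and Theorem~\ref{t:main}, with $\delta=\sqrt\eps$ and $k=3$.

Let $\mathcal P_m$ be the space of even polynomials of degree at most $2m$, modulo constants. It has dimension
$m$. Each $\Lambda_{T,j}$ is a homogeneous polynomial of degree $j$ on $\mathcal P_m$. By
Theorem~\ref{t:main}, these polynomials converge pointwise on the set where
$\lambda_1=\dots=\lambda_{j-1}=0$. The restrictions to this set of homogeneous polynomials of degree $j$ form a
finite-dimensional space. So $\lambda_j$ is the restriction of such a polynomial $\tilde\lambda_j$.

In particular, $\lambda_3$ is a cubic form on the balanced polynomials. For even $n\ge4$, the polynomials
$\mathrm H_n+a\mathrm H_{2n+2}$ are even and balanced. The second statement therefore follows from
Proposition~\ref{p:third}.

Finally, $(\tilde\lambda_1,\tilde\lambda_3,\dots,\tilde\lambda_{2m-3})$ is an odd continuous map from the unit
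sphere of $\mathcal P_m$ to $\R^{m-1}$. It has a zero by the Borsuk--Ulam theorem. At this zero, induction on
$j$ and \eqref{e:parity} show that $\lambda_1=\dots=\lambda_{2m-2}=0$.
\end{proof}

\end{document}
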